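\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}

\newcommand{\Lie}[1]{\mathfrak{#1}}
\newcommand{\g}{\Lie{g}}
\newcommand{\h}{\Lie{h}}
\newcommand{\s}{\Lie{s}}
\newcommand{\n}{\Lie{n}}
\newcommand{\p}{\Lie{p}}
\newcommand{\q}{\Lie{q}}
\newcommand{\w}{\Lie{w}}
\newcommand{\fa}{\Lie{a}}
\newcommand{\fl}{\Lie{l}}
\newcommand{\fu}{\Lie{u}}
\newcommand{\fr}{\Lie{r}}
\newcommand{\ff}{\Lie{f}}
\newcommand{\fv}{\Lie{v}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\de}{\partial}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

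\begin{document}

\title[Brody's theorem for homogeneous manifolds]{Brody's theorem for homogeneous complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complex manifold whose group of biholomorphisms acts transitively. We prove that $M$ is Kobayashi hyperbolic, and hence biholomorphic to a homogeneous bounded domain, if and only if every holomorphic map $\C\to M$ is constant. Neither an invariant metric nor a transitive Lie group is assumed to exist. We also show that all holomorphic maps from a homogeneous complex manifold to spaces without entire curves factor through a single equivariant submersion onto a homogeneous bounded domain.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An entire curve in a complex manifold $M$, i.e.\ a nonconstant holomorphic map $\C\to M$, is the most evident obstruction to Kobayashi hyperbolicity. Manifolds without entire curves are called \emph{Brody hyperbolic}, after the theorem of R.~Brody \cite{Bro} that on a compact manifold there is no other obstruction. For noncompact manifolds this fails. For instance, the domain
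\[
\{(z,w)\in\C^2: |z|<1,\ |zw|<1\}\setminus\{(0,w):|w|\ge 1\}
\]
of D.~Eisenman and L.~Taylor is Brody hyperbolic but not Kobayashi hyperbolic (see \cite{Kob}).

It is natural to ask whether compactness can be replaced by homogeneity. A.~Kodama and H.~Shima \cite{KoSh} proved that a Brody hyperbolic K\"ahler manifold with a transitive solvable Lie group of holomorphic isometries is a homogeneous bounded domain. T.~Urata \cite{Ura} observed that Brody's argument works whenever a group of automorphisms acts with compact quotient \emph{and preserves a Hermitian metric} (cf.\ \cite{Kob}, Sect.~3.6). The Kobayashi pseudodistance of general homogeneous spaces of real Lie groups was studied by B.~Gilligan \cite{Gil} and J.~Winkelmann \cite{Win1}. To our knowledge, the case of a transitive solvable Lie group goes back to \cite{Win1}, and the general question has remained open.

The difficulty lies in the isotropy group. When it is noncompact there may be no invariant metric, and a limit of rescaled discs can leave the manifold (cf.\ Example \ref{TUBE}).

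Here a complex manifold $M$ is called \emph{homogeneous} if its group $\Aut(M)$ of biholomorphisms acts transitively. This is weaker than homogeneity under a Lie group, as the domain $\{zw\neq1\}\subset\C^2$ shows (\cite{Win2}, cf.\ \cite{HuIs}). Our main result answers the question in this generality.

\begin{theorem}\label{main}
A homogeneous complex manifold is Kobayashi hyperbolic if and only if it contains no entire curve.
\end{theorem}

K.~Nakajima \cite{Nak} proved that a Kobayashi hyperbolic homogeneous manifold is biholomorphic to a homogeneous Siegel domain of type II, or equivalently to a homogeneous bounded domain. Thus every other homogeneous complex manifold has an entire curve through each of its points. This applies, e.g., to all those which are not Stein or not contractible.

The starting point of the proof is an idea of F.~Bracci, A.~Iannuzzi and B.~McKay \cite{BIM}. They analyse a hyperbolic homogeneous manifold with an invariant holomorphic foliation by linearizing the isotropy group along and across a leaf, and then passing to the space of leaves. In our situation the manifold is not known to be hyperbolic, but the leaves are, by induction on the dimension. Linearization along a leaf shows that the unipotent part of the isotropy fixes the leaf pointwise. Differentiating this fact across the leaves gives a strong restriction on the transverse action, and for a maximal foliation this restriction forces the unipotent part to be trivial.

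We proceed in the following order. In Section \ref{PREL} we collect three ways of producing entire curves, and we attach to $M$ a Lie algebra of formal vector fields. Its construction is carried out in Appendix \ref{JETS}. In Section \ref{LEAVES} we study the isotropy along the leaves of an invariant foliation. In Section \ref{PROOF} we prove Theorem \ref{main} and give an example.

In Section \ref{UNIV} we derive the following consequence for arbitrary homogeneous manifolds.

\begin{corollary}\label{universal}
Let $M$ be a homogeneous complex manifold. There exist a homogeneous bounded domain $D$, possibly a point, and a surjective $\Aut(M)$-equivariant holomorphic submersion $\pi\colon M\to D$ such that every holomorphic map from $M$ to a Brody hyperbolic complex space factors through $\pi$.
\end{corollary}

In particular, if the bounded holomorphic functions on $M$ are constant, then every complex space which receives a nonconstant holomorphic map from $M$ contains an entire curve.

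\section{Preliminaries}\label{PREL}

Complex manifolds are connected and second countable, and \emph{hyperbolic} means Kobayashi hyperbolic. A holomorphic vector field is \emph{complete} if its flow is defined for all real times.

We use the following standard facts (see \cite{Kob}). A manifold is hyperbolic if and only if its universal covering is. If $F$ is hyperbolic, then $\Aut(F)$ is a Lie group acting properly on $F$. Its isotropy groups are compact, hence linear in suitable local coordinates by Bochner's theorem. In particular, a complete holomorphic vector field on $F$ which vanishes at a point, and has nilpotent linear part there, is zero.

For any complex manifold $M$, the group $\Aut(M)$ is a Polish group in the compact-open topology. By a theorem of E.~G.~Effros \cite{Eff}, the orbit maps of a continuous transitive action of a Polish group on a Polish space are open. So, if $M$ is homogeneous and $o\in M$, then
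\begin{equation}\label{effros}
\Aut(M)\to M,\quad \gamma\mapsto\gamma(o),\quad\text{is an open map.}
\end{equation}

The next lemma is classical. Part (iii) is the argument of Brody and Urata.

\begin{lemma}\label{curves}
Let $M$ be a Brody hyperbolic manifold and $o\in M$.
\begin{itemize}
\item[(i)] If $\xi,\eta$ are commuting complete holomorphic vector fields with $\xi(o)=i\eta(o)$, then $\eta(o)=0$.
\item[(ii)] If $\gamma\in\Aut(M)$ fixes $o$, then all eigenvalues of $d\gamma_o$ have modulus one.
\item[(iii)] If $M$ is homogeneous and $\{d\gamma_o:\gamma\in\Aut(M),\ \gamma(o)=o\}$ is relatively compact in $GL(T_oM)$, then $M$ is hyperbolic.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The field $\xi-i\eta$ is invariant under both flows, so it vanishes on the image of $s+it\mapsto\exp(s\eta)\exp(t\xi)(o)$. This map is therefore holomorphic, hence constant.

(ii) Suppose not. After replacing $\gamma$ by $\gamma^{-1}$ if necessary, an eigenvalue $\mu$ of maximal modulus satisfies $|\mu|>1$. No power $\mu^j$ with $j\geq2$ is an eigenvalue. Hence, by Poincar\'e's theorem, the equation $f(\mu\zeta)=\gamma(f(\zeta))$ is solved by a holomorphic germ $f\colon(\C,0)\to(M,o)$ with $f'(0)\neq0$. The equation extends $f$ to an entire curve.

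(iii) There is an invariant Hermitian metric on $M$. It is continuous by \eqref{effros} and complete by homogeneity. If $M$ is not hyperbolic, the derivatives at the origin of the holomorphic maps from the unit disc to $M$ are unbounded. Brody's reparametrization lemma then gives holomorphic maps $f_j\colon\{|\zeta|<R_j\}\to M$ with $R_j\to\infty$, $\|f_j'(0)\|=1$ and $\|f_j'\|\le2$. Composing with automorphisms we arrange that $f_j(0)=o$. By Ascoli's theorem a subsequence converges to an entire curve.
\end{proof}

Fix $o\in M$. Let $\w$ be the complex Lie algebra of formal holomorphic vector fields at $o$, and for $k\ge0$ let $\w_k$ consist of the fields whose $k$-jet is zero. Thus $\w/\w_0=T_oM$. The \emph{linear part} $\lambda(\xi)$ of $\xi\in\w_0$ is the endomorphism of $T_oM$ induced by $\ad\xi$. For a subspace $\Lie b\subset\w$ we put $\Lie b(o)=\{\xi(o):\xi\in\Lie b\}$. A real subalgebra $\g\subset\w$ is \emph{transitive} if $\g(o)=T_oM$.

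The subspaces $\w_k$ define a linearly compact topology on $\w$. Closed subspaces of linearly compact spaces, and quotients by them, are linearly compact. A continuous linear map between such spaces has closed image and is open onto its image (see \cite{Gui1}).

\begin{lemma}\label{effective}
Let $\g\subset\w$ be a transitive real subalgebra and $\Lie b\subset\w_0$ a real subspace with $[\g,\Lie b]\subset\Lie b$. Then $\Lie b=0$.
\end{lemma}

\begin{proof}
Bracketing with $x\in\g$ differentiates the lowest order term of an element of $\Lie b$ in the direction $x(o)$. So the order of vanishing of a nonzero element of $\Lie b$ can always be lowered within $\Lie b$, which is absurd.
\end{proof}

The following Lie algebra takes the place of the Lie algebra of $\Aut(M)$, which a priori is not defined.

\begin{proposition}\label{formal}
Let $M$ be a simply connected, Brody hyperbolic, homogeneous manifold. There is a closed, transitive, real subalgebra $\g\subset\w$ with the following properties, where
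\[
\h=\g\cap\w_0,\qquad \fu=\{\xi\in\h:\lambda(\xi)\text{ is nilpotent}\}.
\]
\begin{itemize}
\item[(i)] For $\xi\in\h$ the eigenvalues of $\lambda(\xi)$ lie in $i\R$, and $\fu$ is an ideal of $\h$.
\item[(ii)] If $\fu=0$, then $M$ is hyperbolic.
\item[(iii)] If $\dim\g<\infty$, then every element of $\g$ is the Taylor series of a complete holomorphic vector field on $M$.
\item[(iv)] Let $\fl$ be a real subalgebra such that $\h\subset\fl\subset\g$ and $\fl(o)$ is a complex subspace. Then there is a homogeneous, injectively immersed complex submanifold $F$ through $o$ with $T_oF=\fl(o)$. If $F$ is hyperbolic, then every element of $\fl$ is formally tangent to $F$ and restricts to the Taylor series of a complete holomorphic vector field on $F$.
\end{itemize}
\end{proposition}

The proof is in Appendix \ref{JETS}, where $F$ is obtained as a leaf of an invariant foliation. Note that $\fu$ contains $\g\cap\w_1$. So it is open, and of finite codimension, in $\g$.

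\section{Nilpotent isotropy vanishes on the leaves}\label{LEAVES}

In this section and the next we make the following assumption.
\begin{itemize}
\item[(A)] $M$ is a simply connected, Brody hyperbolic, homogeneous manifold, and Theorem \ref{main} holds in dimensions less than $\dim M$.
\end{itemize}
Let $\g\supset\h\supset\fu$ be as in Proposition \ref{formal}. Put
\[
\hat\g=\g+i\g\subset\w,\qquad \hat\g_0=\hat\g\cap\w_0 .
\]
Then $\hat\g$ is a closed complex subalgebra, and $\hat\g=\g+\hat\g_0$ by transitivity.

The infinitesimal counterpart of an invariant holomorphic foliation of positive codimension is a complex subalgebra $\p$ with $\hat\g_0\subset\p\subsetneq\hat\g$. Given such a $\p$, set $\fl=\g\cap\p$ and $E=\p(o)$. Then
\[
\p=\hat\g_0+\fl,\qquad \fl=\{\xi\in\g:\xi(o)\in E\},\qquad \hat\g/\p=T_oM/E\neq0 .
\]
Let $F$ be the leaf attached to $\fl$ by Proposition \ref{formal}(iv). It may be a point. It is homogeneous, Brody hyperbolic and of smaller dimension than $M$, hence hyperbolic by (A). Let $\ff$ be the kernel of the restriction of $\fl$ to $F$. It is an ideal of $\fl$ contained in $\h$.

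Part (ii) of the next proposition is an infinitesimal form of the fact that a holomorphic family of automorphisms of a hyperbolic manifold is constant (\cite{Roy}, cf.\ \cite{BIM}, Lemma 4.1). As usual, $[\fu,\g]$ denotes the real span of the brackets.

\begin{proposition}\label{key}
For every $\p$ as above the following hold.
\begin{itemize}
\item[(i)] $\fu$ is the set of elements of $\ff$ acting nilpotently on $\hat\g/\p$, and it is an ideal of $\fl$.
\item[(ii)] $[\fu,\g]\cap\fl\subset\ff$.
\item[(iii)] If $\fr$ is an ideal of $\g$ contained in $\fl$, then $\fu\cap\fr=0$ and $[\fu,\fr]=0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) An element of $\fu$ restricts to a complete field on $F$ which vanishes at $o$ with nilpotent linear part. This field is zero, so $\fu\subset\ff$. The linear part of an element of $\ff$ is zero on $E$. Hence it is nilpotent if and only if it is nilpotent on $T_oM/E$. This proves the first assertion.

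Consider the invariant symmetric form on $\fl$ given by
\[
\tau(\xi,\eta)=\operatorname{Re}\tr_{\hat\g/\p}(\ad\xi\,\ad\eta).
\]
The elements of $\ff$ act with imaginary eigenvalues. So $\tau$ is negative semidefinite on $\ff$, and its null vectors in $\ff$ are exactly the elements of $\fu$. Thus $\fu=\ff\cap\ff^\perp$ is an ideal of $\fl$.

(ii) We first check the following.

\smallskip\noindent{\it Claim.} Every element of $\p$ is formally tangent to $F$.

\smallskip\noindent{\it Proof of claim.}
Let $I$ be the ideal of $F$ in the ring of formal power series at $o$. Since $\fl$ is tangent to $F$ and $\fl(o)=T_oF$, a series $\varphi$ lies in $I$ if and only if $(L\varphi)(o)=0$ for all $L$ in the enveloping algebra $U(\fl)$. Regarding all algebras as real, we have $U(\p)=U(\hat\g_0)U(\fl)$ by the Poincar\'e--Birkhoff--Witt theorem. The fields of $\hat\g_0$ vanish at $o$. Hence $\varphi\in I$ if and only if $(L\varphi)(o)=0$ for all $L\in U(\p)$. This condition is $\p$-invariant, and the claim follows.
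\smallskip

Now let $\eta=\sum_j[u_j,x_j]\in\fl$, with $u_j\in\fu$ and $x_j\in\g$. Choose $x_j'\in\g$ with $x'_j(o)=ix_j(o)$, and put $\eta'=\sum_j[u_j,x'_j]\in\g$. The fields $x_j'-ix_j\in\hat\g_0$ are tangent to $F$, while the $u_j$ vanish along $F$. Therefore $\eta'-i\eta$ vanishes along $F$. In particular $\eta'(o)\in E$, so that $\eta'\in\fl$. Hence both $\eta|_F$ and $i\eta|_F=\eta'|_F$ are complete fields on $F$. Lemma \ref{curves}(i), applied at each point of $F$, gives $\eta|_F=0$.

(iii) Let $v\in\fu\cap\fr$. By (ii) we have $[v,\g]\subset\ff\subset\h$, so $v\in\w_1$. Let $x,x'\in\g$ with $x'(o)=ix(o)$. Then $[v,x'-ix]\in[\w_1,\w_0]\subset\w_1$, i.e.
\[
\lambda([v,x'])=i\lambda([v,x]).
\]
Both $\lambda([v,x'])$ and $\lambda([v,x])$ have imaginary eigenvalues, so they are nilpotent. Thus $\fu\cap\fr$ is an ideal of $\g$, and it vanishes by Lemma \ref{effective}. Finally, $[\fu,\fr]\subset\fu\cap\fr$ by (i).
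\end{proof}

\section{The isotropy is compact}\label{PROOF}

We keep assumption (A) and suppose, aiming at a contradiction, that $\fu\ne0$.

Since $\hat\g_0$ has finite codimension in $\hat\g$, we can choose $\p$ to be a maximal proper complex subalgebra containing it. Let $\hat\fr$ be the largest ideal of $\hat\g$ contained in $\p$. It is closed. Put
\[
\hat\s=\hat\g/\hat\fr,\qquad \fr=\g\cap\hat\fr .
\]
\emph{A bar will denote the image in $\hat\s$}, and we write $\s$ for the image of $\g$. Then $\bar\p$ is an open maximal subalgebra of $\hat\s$ containing no nonzero ideal, $\s$ is closed, and
\begin{equation}\label{span}
\s+i\s=\hat\s,\qquad \s+\bar\p=\hat\s,\qquad \s\cap\bar\p=\bar\fl\neq\s .
\end{equation}
By Proposition \ref{key}, $\bar\fu$ is a nonzero ideal of $\bar\fl$ and, since $\fr\subset\fl$,
\begin{equation}\label{star}
[\bar\fu,\s]\cap\bar\fl\subset\bar\ff .
\end{equation}
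Moreover, the elements of $\bar\ff$ have imaginary eigenvalues on $\hat\s/\bar\p$, and those which act nilpotently belong to $\bar\fu$.

We shall use E.~Cartan's classification in the following form (\cite{Gui2}; see also the introduction of \cite{CaKa}). Consider an infinite dimensional, linearly compact, complex Lie algebra having an open maximal subalgebra which contains no nonzero ideal. Then the algebra is isomorphic to one of
\[
W_m,\quad S_m,\quad H_m,\quad K_m,\quad CS_m,\quad CH_m .
\]
The first four are the simple algebras of all, of divergence free, of Hamiltonian, and of contact formal vector fields at $0\in\C^m$. The last two are obtained from $S_m$ and $H_m$ by adding the Euler field. In each case the subalgebra in question is unique, and it consists of the fields vanishing at $0$.

\begin{lemma}\label{finite}
The algebra $\g$ is finite dimensional.
\end{lemma}

\begin{proof}
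As $\fu$ has finite codimension and $\fu\cap\fr=0$, the ideal $\fr$ is finite dimensional. So it is enough to exclude that $\hat\s$ is one of Cartan's algebras. Suppose it is, and let $\hat\s'$ be its simple ideal $W_m$, $S_m$, $H_m$ or $K_m$. The centralizer of $\hat\s'$ is zero, hence every nonzero closed ideal of $\hat\s$ contains $\hat\s'$.

The subspace $\s\cap i\s$ is a closed ideal of $\hat\s$. If it is zero, then conjugation with respect to $\s$ is a continuous antilinear automorphism of $\hat\s$. By uniqueness it preserves $\bar\p$, so $\bar\p=\bar\fl\oplus i\bar\fl$. This contradicts \eqref{span}. Hence $\s\supset\hat\s'$.

Choose coordinates in which the volume form is standard, the symplectic form is $\sum_j dz_{2j-1}\wedge dz_{2j}$, or the contact form is $dz_1+\sum_j(z_{2j}\,dz_{2j+1}-z_{2j+1}\,dz_{2j})$, respectively. Write $\de_j=\de/\de z_j$ and put
\[
Y=0\ \text{ for }W_m,\qquad Y=-z_2\de_2\ \text{ for }S_m,H_m,\qquad Y=\tfrac12\sum_{j>1}z_j\de_j\ \text{ for }K_m .
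\]
Then $\hat\s'$ contains $\de_1$ and the fields
\[
\xi_k=z_1^{k+1}\de_1+(k+1)z_1^kY,\qquad k\ge0,
\]
and $[\de_1,\xi_k]=(k+1)\xi_{k-1}$ for $k\geq1$. Since $\bar\fu$ is open in $\s$, it contains $\xi_k$ for large $k$. If $k\geq1$ and $\xi_k\in\bar\fu$, then $\xi_{k-1}\in\bar\ff$ by \eqref{star}. If moreover $k\geq2$, then $\xi_{k-1}$ has zero linear part and so lies in $\bar\fu$. Descending, we get $\xi_0\in\bar\ff$. But $\xi_0=z_1\de_1+Y$ has a nonzero real eigenvalue on $\hat\s/\bar\p$, a contradiction.
\end{proof}

By Proposition \ref{formal}(iii) we may now regard $\g$ as a Lie algebra of complete holomorphic vector fields on $M$. It embeds in $\w/\w_k$ for large $k$. For $\xi\in\h$, the eigenvalues of $\ad\xi$ on $\w/\w_k$ are integral combinations of those of $\lambda(\xi)$. Consequently:
\begin{equation}\label{spectrum}
\begin{gathered}
\text{for $\xi\in\h$ the eigenvalues of $\ad\xi$ on $\g$ lie in $i\R$,}\\
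\text{and $\ad\xi$ is nilpotent if and only if $\xi\in\fu$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{notss}
The algebra $\hat\s$ is not semisimple.
\end{lemma}

\begin{proof}
Suppose it is. The radical of $\s$ spans a solvable ideal of $\hat\s$, so $\s$ is semisimple too. Let $\s^\C$ be its abstract complexification, with conjugation $\sigma$. Let $\q$ be the preimage of $\bar\p$ under the surjection $\s^\C\to\hat\s$. Then $\q$ is a maximal subalgebra with $\s+\q=\s^\C$ and $\s\cap\q=\bar\fl$. It follows that
\[
\q+\sigma\q=\s^\C,\qquad \q\cap\sigma\q=\bar\fl^{\,\C}.
\]
A maximal subalgebra of a complex semisimple Lie algebra is either parabolic or reductive in that algebra (\cite{Bou}, Ch.~VIII, \S10).

Assume first that $\q$ is parabolic. The intersection of two parabolic subalgebras contains a Cartan subalgebra of $\s^\C$. Hence, if $\Lie c$ is a Cartan subalgebra of $\bar\fl$, then $\Lie c^\C$ is a Cartan subalgebra of $\s^\C$. The algebra $\bar\fu^\C$ is normalized by $\Lie c^\C$, and it consists of nilpotent elements by \eqref{spectrum} and Engel's theorem. So it is a sum of root spaces.

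Let $\alpha$ be one of its roots, with coroot $H_\alpha$. Then $H_\alpha\in[\bar\fu^\C,\s^\C]$, so by \eqref{star}
\[
H_\alpha+\sigma H_\alpha\in[\bar\fu,\s]\cap\Lie c\subset\bar\ff .
\]
This element is a sum of two coroots, hence semisimple with real eigenvalues. By \eqref{spectrum} it is zero. Thus $\sigma$ exchanges the root spaces of $\alpha$ and $-\alpha$, and both lie in $\bar\fu^\C$. Then $H_\alpha\in\bar\fu^\C$, which is absurd.

Assume now that $\q$ is reductive in $\s^\C$. We show that the Killing form of $\s^\C$ is nondegenerate on $\q\cap\sigma\q$. This is essentially a result of A.~L.~Onishchik \cite{Oni}. Being maximal, $\q$ is its own normalizer. So $\q$ and $\sigma\q$ are the Lie algebras of connected reductive algebraic subgroups $Q$ and $Q'$ of the adjoint group $S$ of $\s^\C$. The set $QQ'$ is Zariski open in $S$.

Choose a maximal compact subgroup $K\subset S$ and $a\in S$ such that both $\q$ and $\Ad(a)\sigma\q$ are complexifications of subalgebras of the Lie algebra $\Lie k$ of $K$. We may replace $a$ by any element of the Zariski dense set $Ka$. So we may assume that $a=bb'$, with $b\in Q$ and $b'\in Q'$. Then
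\[
\Ad(b)(\q\cap\sigma\q)=\q\cap\Ad(a)\sigma\q
\]
is the complexification of a subalgebra of $\Lie k$, and the Killing form is nondegenerate on it.

On the other hand, $\bar\fu$ is an ideal of $\bar\fl$ acting nilpotently on $\s$. So it acts trivially on the composition factors of the $\bar\fl$-module $\s$, and it is orthogonal to $\bar\fl$ for the Killing form. Hence $\bar\fu=0$, again a contradiction.
\end{proof}

For the remaining case we need a special element of $\fu$. The descent used to find it is a variant of a well known lemma of A.~I.~Kostrikin on ad-nilpotent elements (cf.\ \cite{Kos}).

\begin{lemma}\label{jordan}
There is a nonzero $e\in\fu$ with $(\ad e)^2\g\subset\fu$.
\end{lemma}

\begin{proof}
Let $u\in\fu$ be nonzero. The derivation $\delta=\ad u$ of $\g$ is nilpotent, and it is nonzero by Lemma \ref{effective}. Let $m=m(u)\ge1$ be the largest integer with $\delta^m\ne0$, and put $\Lie b(u)=\delta^m\g$. The automorphisms $\varphi_t=\exp(t\delta)$ satisfy $t^{-m}\varphi_t\to\delta^m/m!$ as $t\to\infty$. For $x,y\in\g$ we have
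\[
[\varphi_tx,\varphi_ty]=\varphi_t[x,y]=O(t^m),\qquad
(\ad\varphi_tx)^3=\varphi_t(\ad x)^3\varphi_{-t}=O(t^{2m}).
\]
Divide by $t^{2m}$ and $t^{3m}$ respectively, and let $t\to\infty$. We find that $\Lie b(u)$ is abelian and that $(\ad y)^3=0$ for all $y\in\Lie b(u)$.

The values of $\Lie b(u)$ at $o$ form the image of $\lambda(u)^m$, which is a complex subspace. By Lemma \ref{curves}(i) this subspace is zero. So $\Lie b(u)\subset\h$, and then $\Lie b(u)\subset\fu$ by \eqref{spectrum}.

Take a nonzero $e\in\Lie b(u)$. Then $m(e)\le2$, so $(\ad e)^2\g$ is either zero or equal to $\Lie b(e)\subset\fu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Hyperbolic manifolds contain no entire curves. For the converse we use induction on the dimension, the case of a point being trivial. The universal covering of a Brody hyperbolic homogeneous manifold has the same two properties. So we may assume (A), and by Proposition \ref{formal}(ii) it suffices to show that $\fu=0$.

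Suppose $\fu\neq0$ and use the notation above. We shall construct two vector fields which contradict Lemma \ref{curves}(i).

By Lemmas \ref{finite} and \ref{notss}, the finite dimensional algebra $\hat\s$ has a nonzero abelian ideal $\fa$. By maximality $\hat\s=\bar\p+\fa$. The centralizer of $\fa$ in $\bar\p$ is then an ideal of $\hat\s$, hence zero. Thus
\[
\hat\s=\bar\p\ltimes\fa ,
\]
and $\bar\p$ acts faithfully on $\fa$. The action is irreducible, again by maximality. In particular $\bar\p$ is reductive. Put $\fv=\s\cap\fa$, an ideal of $\s$.

\smallskip\noindent{\it Claim 1.} $\fa=\fv\oplus i\fv$.

\smallskip\noindent{\it Proof of claim.}
The radical of $\hat\s$ is the sum of $\fa$ and the center of $\bar\p$. Since $\bar\p\neq0$, we get $[\hat\s,\operatorname{rad}\hat\s]=\fa$. The surjection $\s^\C\to\hat\s$ maps radical onto radical. Hence $[\s,\operatorname{rad}\s]$ spans $\fa$ over $\C$, and so does $\fv$.

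The ideal $\fv\cap i\fv$ of $\hat\s$ is either $0$ or $\fa$. In the latter case $\s=\bar\fl\ltimes\fa$, so $\bar\fl$ spans $\bar\p$. By Engel's theorem, the common kernel of $\bar\fu$ on $\fa$ is then a nonzero $\bar\p$-invariant subspace. It must equal $\fa$, contradicting faithfulness. This proves the claim.
\smallskip

Define two ideals of $\g$ by
\[
\n=\{x\in\g:\bar x\in\fv,\ [x,\fr]=0\},\qquad \Lie z=\n\cap\fr .
\]

\noindent{\it Claim 2.} $\bar\n=\fv$ and $E=\Lie z(o)+i\Lie z(o)$.

\smallskip\noindent{\it Proof of claim.}
The centralizer of $\fr$ is an ideal of $\g$, and it contains $\fu$ by Proposition \ref{key}(iii). So $[u,y]\in\n$ whenever $u\in\fu$, $y\in\g$ and $\bar y\in\fv$. As $[\bar\fu,\fv]\neq0$, the ideal $\bar\n$ of $\s$ is nonzero. By irreducibility it spans $\fa$, so $\bar\n=\fv$ by Claim~1.

In particular $[\fu,\n]\neq0$. If the complex subalgebra $\hat\g_0+\n+i\n$ were proper, we could apply Proposition \ref{key}(iii) to it and obtain $[\fu,\n]=0$. Therefore $T_oM=\n(o)+i\n(o)$. Write a vector of $E$ as $x(o)+iy(o)$, with $x,y\in\n$. Then $\bar x+i\bar y\in\bar\p\cap\fa=0$. By Claim~1 we get $\bar x=\bar y=0$, i.e.\ $x,y\in\Lie z$. The reverse inclusion holds since $\Lie z\subset\p$, and the claim is proved.
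\smallskip

Let $e$ be as in Lemma \ref{jordan}. The image of $\fu\cap\n$ lies in $\bar\p\cap\fa=0$, so $\fu\cap\n\subset\fu\cap\fr=0$. Hence
\begin{equation}\label{square}
(\ad e)^2\n=0,\qquad [e,\fr]=0 .
\end{equation}
Since $\bar e\ne0$, there is $v\in\fv$ with $[v,\bar e]\neq0$.

Let $G$ be the group of automorphisms of $\hat\g$ generated by $\exp(\ad\g)$. It preserves $\g$, $\n$ and $\fr$, and it acts on $\hat\s$ through the group $\exp(\ad\fa)\rtimes P$, where $P$ is generated by $\exp(\ad\bar\p)$. Because $\s+\bar\p=\hat\s$, the induced map
\[
G\to(\exp(\ad\fa)\rtimes P)/P\cong\fa
\]
is a submersion. So for small real $t$ there are $g_t\in G$, tending to the identity as $t\to0$, which act on $\hat\s$ as $\exp(\ad(itv))\circ p_t$ with $p_t\in P$.

Fix $t\neq0$ so small that $\xi=g_te\in\g$ satisfies $[v,\bar\xi]\neq0$. Choose $y\in\n$ with $\bar y=tv$, and put $\eta=[y,\xi]\in\n$. As $\fa$ is an abelian ideal,
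\[
\bar\xi=p_t\bar e+it[v,p_t\bar e]=p_t\bar e+it[v,\bar\xi]=p_t\bar e+i\bar\eta .
\]
Thus $\xi-i\eta\in\p$, whereas $\bar\eta$ is a nonzero element of $\fa$. In other words,
\[
\xi(o)-i\eta(o)\in E,\qquad \eta(o)\notin E .
\]
By Claim 2 there are $c_1,c_2\in\Lie z$ with $\xi(o)-i\eta(o)=c_1(o)+ic_2(o)$. Then
\[
(\xi-c_1)(o)=i(\eta+c_2)(o)\neq0 .
\]
The relations \eqref{square} hold with $\xi$ in place of $e$. So $[\xi,\eta]=-(\ad\xi)^2y=0$ and $[\xi,\Lie z]=0$. Also $[\Lie z,\n]=0$, by the definition of $\n$. Hence the complete fields $\xi-c_1$ and $\eta+c_2$ commute. This contradicts Lemma \ref{curves}(i).
\end{proof}

The last step of the proof is modelled on the following example.

\begin{example}\label{TUBE}
The group $SL(2,\R)\ltimes\R^2$ acts transitively on $M=\C^2\setminus\R^2$. Its isotropy group at $o=(0,i)$ consists of the maps
\[
\gamma_t(z_1,z_2)=(z_1,z_2+tz_1),\qquad t\in\R .
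\]
So there is no invariant Hermitian metric, although all eigenvalues of this isotropy group are equal to one. Rescaling a small disc through $o$ by means of $\gamma_t$ gives the maps
\[
\zeta\mapsto\gamma_t(\zeta/t,i)=(\zeta/t,i+\zeta).
\]
As $t\to\infty$ they converge to a parametrization of the line $\{z_1=0\}$, which is not contained in $M$. This line meets $M$ in two half-planes, which form the fixed point set of the isotropy group. An entire curve is found in a different direction. The complete fields $\xi=z_2\de_1$ and $\eta=\de_1$ commute and satisfy $\xi(o)=i\eta(o)$, and their orbit is the line $\{z_2=i\}$.
\end{example}

\section{The universal submersion}\label{UNIV}

\begin{proof}[Proof of Corollary \ref{universal}]
Call a holomorphic map from $M$ to a Brody hyperbolic complex space \emph{admissible}. Finite products of admissible maps are admissible, and so are their compositions with automorphisms of $M$. Write $x\sim y$ if $\varphi(x)=\varphi(y)$ for every admissible $\varphi$. This relation is $\Aut(M)$-invariant. Let $\pi\colon M\to D$ be the quotient map. The space $D$ is Hausdorff, since the admissible maps separate its points.

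The map $\pi$ is open. Indeed, let $U$ be open and $y\sim x\in U$. The automorphisms $\gamma$ with $\gamma(x)\in U$ form a neighbourhood of the identity. By \eqref{effros}, the points $\gamma(y)$ then fill a neighbourhood of $y$, which is contained in $\pi^{-1}(\pi(U))$.

Let $N_x\subset T_xM$ be the intersection of the kernels of the differentials of all admissible maps. By homogeneity its codimension $r$ is independent of $x$. Given $x$, there is an admissible $\varphi$ with $\ker d\varphi_x=N_x$. Its rank is at least $r$ near $x$ and at most $r$ everywhere. So $N$ is the tangent bundle of a holomorphic foliation, and in a small Frobenius chart $U$ at $x$ the plaques are the fibers of $\varphi|_U$. All admissible maps are constant on plaques. Hence the plaques are precisely the intersections of $U$ with the equivalence classes.

It follows that $\pi$ maps a small complex transversal $Z_x$ through $x$ homeomorphically onto an open subset of $D$. If $x\sim y$, choose an admissible $\varphi$ of rank $r$ at both points. Near $x$, the transition map from $Z_x$ to $Z_y$ is $(\varphi|_{Z_y})^{-1}\circ\varphi|_{Z_x}$, which is holomorphic. Thus $D$ is a homogeneous complex manifold, $\pi$ is an equivariant holomorphic submersion, and every admissible map descends to a holomorphic map on $D$.

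These maps separate the points of $D$ and are constant on entire curves. So $D$ is Brody hyperbolic. By Theorem \ref{main} and \cite{Nak}, it is biholomorphic to a homogeneous bounded domain.
\end{proof}

\appendix
\section{}\label{JETS}

This appendix contains the proof of Proposition \ref{formal}. It follows the classical passage from a transitive pseudogroup to its formal Lie algebra (see \cite{GuSt}), with the isotropy groups replaced by their Zariski closures. Throughout, $M$ is as in that proposition and $\Gamma=\Aut(M)$.

Since $\Gamma$ is not known to be a Lie group, we need a regularity statement. It rests on a theorem of D.~Repov\v s, A.~B.~Skopenkov and E.~V.~\v S\v cepin \cite{RSS}: a locally compact subset $\Sigma$ of a smooth manifold is a $C^1$ submanifold if, for any $x,y\in\Sigma$, some local $C^1$ diffeomorphism of the ambient manifold takes the germ $(\Sigma,x)$ onto the germ $(\Sigma,y)$.

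\begin{lemma}\label{smooth}
Let $Q\to M$ be a smooth fiber bundle. Suppose that the action of $\Gamma$ lifts to an action by diffeomorphisms of $Q$, which is continuous for the $C^\infty$ topology on compact sets. Then every $\Gamma$-invariant section of $Q$ is smooth.
\end{lemma}

\begin{proof}
An invariant section is continuous by \eqref{effros}. Its image $\Sigma$ is closed in $Q$ and is an orbit of $\Gamma$. So it is a $C^1$ submanifold, of the same dimension as $M$. The bijection $\Sigma\to M$ has a regular point by Sard's theorem, and by homogeneity all points are regular. Hence the section is $C^1$. Its $1$-jet is an invariant section of the jet bundle $J^1Q$, so the argument can be iterated.
\end{proof}

Let $R^k$ be the manifold of $k$-jets at $o$ of local biholomorphisms from a neighbourhood of $o$ into $M$. It is a principal bundle over $M$, whose structure group $G^k$ consists of the jets fixing $o$. The group $\Gamma$ acts on it by composition on the left. The tangent space of $R^k$ at the jet $\iota$ of the identity is $\w/\w_k$.

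Regard $G^k$ as a real linear algebraic group. Let $H^k\subset G^k$ be the real Zariski closure of the group of $k$-jets of the isotropy group $\Gamma_o$. Then $\gamma(o)\mapsto j^k\gamma\cdot H^k$ is an invariant section of $R^k/H^k$. By Lemma \ref{smooth},
\[
B^k=\{j^k\gamma\circ h:\gamma\in\Gamma,\ h\in H^k\}
\]
is a smooth principal $H^k$-subbundle of $R^k$. Put $\g^k=T_\iota B^k\subset\w/\w_k$.

The image of a homomorphism of real algebraic groups is an open subgroup of finite index in its Zariski closure. Hence $H^{k+1}\to H^k$ has open image, and $\g^{k+1}\to\g^k$ is surjective. Define
\[
\g=\varprojlim\g^k\subset\w .
\]
This is a closed real subspace which projects onto each $\g^k$. In particular $\g(o)=T_oM$, and $\h=\g\cap\w_0$ projects onto the Lie algebra of each $H^k$.

The canonical $\w/\w_k$-valued $1$-form $\theta^k$ on $R^{k+1}$ is given by
\[
\theta^k\Big(\frac{d}{dt}\Big|_{0}\,j^{k+1}\varphi_t\Big)=\frac{d}{dt}\Big|_{0}\,j^k(\varphi_0^{-1}\circ\varphi_t).
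\]
It is $\Gamma$-invariant, and it is equivariant for the natural algebraic representation of $G^{k+1}$ on $\w/\w_k$. On $R^{k+2}$ it satisfies the structure equation
\begin{equation}\label{MC}
d\theta^k(X,Y)=\pm[\theta^{k+1}(X),\theta^{k+1}(Y)]
\end{equation}
(see \cite{GuSt}). Here the bracket of two $(k+1)$-jets is a $k$-jet, and the sign depends only on conventions.

\begin{lemma}\label{algebra}
The form $\theta^k$ maps each tangent space of $B^{k+1}$ onto $\g^k$, and $\g$ is a subalgebra of $\w$.
\end{lemma}

\begin{proof}
Conjugation by an element of $\Gamma_o$ preserves $B^k$ and fixes $\iota$. So $\g^k$ is invariant under $\Gamma_o$, and hence under $H^{k+1}$. The first assertion holds at $\iota$, and therefore everywhere by equivariance. Restricting \eqref{MC} to $B^{k+2}$ now gives $[\g^{k+1},\g^{k+1}]\subset\g^k$ for all $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{formal}]
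(i) Take a composition series of the complex $\Gamma_o$-module $T_oM$, with factors $V_1,\dots,V_d$. By Lemma \ref{curves}(ii), the traces of $\Gamma_o$ on $V_j$ are bounded. By Burnside's theorem the image of $\Gamma_o$ spans $\operatorname{End}(V_j)$, on which the trace form is nondegenerate. So this image is bounded, and it preserves a Hermitian product on $V_j$. The Zariski closure $H^1$ preserves the same series and the same products. This gives a homomorphism
\[
\rho\colon H^1\to U(V_1)\times\dots\times U(V_d).
\]
The Lie algebra of $H^1$ is $\lambda(\h)$. So its elements have imaginary eigenvalues, and $\fu$ is the kernel of the action of $\h$ on $\bigoplus_jV_j$.

(ii) The kernel of $\rho$ is a unipotent real algebraic group, hence connected, and its Lie algebra is $\lambda(\fu)$. The image of $\rho$ is closed, hence compact. So if $\fu=0$ then $H^1$ is compact, and Lemma \ref{curves}(iii) applies.

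\smallskip
For the other two parts we pass to connected components. Since $M$ is simply connected, the component $B^k_0$ of $B^k$ through $\iota$ is a principal bundle under the identity component $H^k_0$ of $H^k$. For $k\geq1$ the kernel of $H^k\to H^1$ is unipotent, hence connected. So $B^k_0$ is the preimage of $B^1_0$ in $B^k$.

Let $\Gamma'$ be the stabilizer of $B^1_0$ in $\Gamma$. It is an open subgroup of finite index. By \eqref{effros} its orbits in $M$ are open, so it is transitive. Thus
\begin{equation}\label{component}
B^k_0=\{j^k\gamma\circ h:\gamma\in\Gamma',\ h\in H^k_0\}.
\end{equation}
As $\Gamma'_o$ has finite index in $\Gamma_o$, the Zariski closure of its group of $k$-jets contains $H^k_0$.

\smallskip
(iii) For large $k$ we have $\dim B_0^{k+1}=\dim\g^k$. By Lemma \ref{algebra}, $\theta^k$ is then an absolute parallelism on $B_0^{k+1}$. The automorphisms of an absolute parallelism on a connected manifold form a Lie group, in the topology of locally uniform convergence (\cite{Kob2}, Ch.~I, Thm.~3.2). Locally uniform limits of holomorphic maps are holomorphic, and their jets converge as well. Hence $\Gamma'$ embeds in this Lie group as a closed subgroup. So $\Gamma$ is a Lie group, and its identity component is transitive.

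Let $\g'$ be the Lie algebra of $\Gamma$, viewed as an algebra of complete vector fields. Taking Taylor series we have $\g'\subset\g$ and $\g=\g'+\h$. It remains to show that $\h\subset\g'$. The space of $k$-jets of $\g'$ is invariant under $\Gamma_o$, hence under $H^{k+1}$. As this holds for all $k$ and $\g'$ is closed, we get $[\h,\g']\subset\g'$.

Let $\xi\in\h$. The automorphisms $\exp(t\ad\xi)$ of $\g'$ preserve $\g'\cap\w_0$, and they are complex linear on the quotient $T_oM$. Write $M=\tilde G/\tilde G_o$, where $\tilde G$ is the universal covering of the identity component of $\Gamma$. The group $\tilde G_o$ is connected, because $M$ is simply connected. So these automorphisms induce a flow on $M$ which fixes $o$ and normalizes the action of $\tilde G$. Its differentials are complex linear at $o$, and hence everywhere. The flow is therefore a one-parameter subgroup of $\Gamma$. It follows that there is $\eta\in\g'\cap\w_0$ with $[\xi-\eta,\g']=0$. By Lemma \ref{effective}, $\xi=\eta\in\g'$.

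\smallskip
(iv) The subspace $E=\fl(o)$ is invariant under $\lambda(\h)$, hence under $H^1_0$. Transporting it by the frames of $B^1_0$ gives a smooth $\Gamma'$-invariant distribution of complex subspaces on $M$. The pull-back of this distribution to $B^2_0$ is defined by the condition $\theta^0\in E$. If $X$ and $Y$ satisfy this condition, then $\theta^1(X)$ and $\theta^1(Y)$ are $1$-jets of elements of $\fl$, since $\h\subset\fl$. So $d\theta^0(X,Y)\in E$ by \eqref{MC}, and the distribution is integrable by Frobenius' theorem. Let $F$ be its leaf through $o$. It is an injectively immersed complex submanifold. Every $\gamma\in\Gamma'$ with $\gamma(o)\in F$ restricts to an automorphism of $F$, so $F$ is homogeneous.

Suppose that $F$ is hyperbolic, and let $k\ge1$. Since $\Aut(F)$ acts properly, the $k$-jets at $o$ of its elements form a closed submanifold $C^k$ of the jet bundle of $F$. The tangent space of $C^k$ at the identity consists of the $k$-jets of the complete holomorphic fields on $F$. The jets in $C^k$ which fix $o$ form a compact linear group, and such a group is real algebraic.

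Consequently, the elements of $G^k$ which preserve $F$ to order $k$ and restrict to an element of $C^k$ form a real algebraic subgroup. It contains the jets of $\Gamma'_o$, and hence it contains $H^k_0$. By \eqref{component}, every element of $B^k_0$ lying over $F$ restricts to an element of $C^k$.

Now let $\xi\in\fl$. Its $k$-jet is the velocity at $\iota$ of a curve in $B^k_0$ lying over the plaque of $F$ through $o$. Therefore $\xi$ is tangent to $F$ to order $k$, and its restriction agrees to order $k$ with a complete holomorphic field on $F$. Such a field is determined by its $1$-jet, so it does not depend on $k$. This completes the proof.
\end{proof}

\end{document}
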